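\documentclass[a4paper,final]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The order barrier for the strong approximation of subcritical SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
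We determine how well the solution of a subcritical stochastic partial differential equation (SPDE) can be approximated from $N$ linear measurements of its noise. For regular noise, Milstein and Wagner--Platen type schemes reach high strong orders. For space-time white noise, a barrier valid for every choice of measurements is known for the heat equation with linear multiplicative noise. We treat a general class of parabolic systems in $d$ space dimensions, including equations that need renormalisation. Let $\beta$ be the scaling degree of the most singular nonlinear term. If this term is not a total derivative, then the optimal order in $N$ is $\frac12+\frac{\beta}{d+2}$. No adaptive randomised algorithm has a higher order, and Fourier coefficients of the noise suffice to attain it. The order is $1/6$ for the generalised KPZ equation, $1/2$ for $P(\Phi)_2$, $1/5$ for $\Phi^4_3$, and $1/4$ and $1/10$ for the stochastic Yang--Mills equation in dimensions two and three.
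\end{abstract}

\section{Introduction}

We ask how accurately the solution of a parabolic SPDE can be recovered from finitely many linear functionals of its noise. The general class of equations is described in Section~\ref{sec:setting}. A simple example is the generalised KPZ equation on the circle,
\begin{equation}\label{eq:intro}
\partial_t u=\partial_x^2u+f(u)(\partial_xu)^2+G(u)\xi ,
\end{equation}
where $f$ and $G$ are smooth and $\xi$ is space-time white noise. For $f=0$ this is the heat equation with multiplicative noise. In general it has to be renormalised. A numerical scheme first evaluates $N$ linear functionals of $\xi$, such as Wiener increments, their time integrals or stochastic convolutions, and then computes an output from them. The problem is to find the largest order in $N$ that such a scheme can have.

Much work has gone into raising the order. \emph{Finite difference methods} for \eqref{eq:intro} with $f=0$ have order $1/6$ in $N$ (Gy\"ongy~\cite{Gy}). For regular trace class noise, \emph{Milstein type methods} (Jentzen \& R\"ockner~\cite{JR}) and the \emph{exponential Wagner--Platen type method} of Becker, Jentzen \& Kloeden~\cite{BJK} reach temporal orders close to $1$ and $3/2$. Under commutativity conditions these methods need only linear functionals of the noise. For additive white noise in one dimension, higher rates come from \emph{better functionals} \cite{JK,DGK,AGK} or from \emph{weaker error norms} \cite{GS}.

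Less is known about \emph{lower bounds}. For ordinary equations the obstruction is the L\'evy area (Clark \& Cameron~\cite{CC}, Dickinson~\cite{Di}). M\"uller-Gronbach \& Ritter~\cite{MGR} bound the errors of algorithms for stochastic heat equations that evaluate scalar Brownian motions. Davie \& Gaines \cite[Theorem~3.1]{DG} prove that for $f=0$ and $G(u)=u$ no fixed choice of $N$ linear functionals gives an error below $cN^{-1/6}$. For \emph{singular equations}, rates are known for particular approximations, see e.g.\ \cite{MWY} for $\Phi^4_2$. The closest recent result is that of Gerencs\'er, Hsu \& Steele~\cite{GHS}. They show that mollifying the noise of the KPZ equation at scale $\eps$ gives an error of exact order $\eps^{1/2}$, and they expect their strategy to extend to other equations.

Theorem~\ref{thm:main} below identifies the best order over \emph{all} algorithms, for a class of systems that reaches up to criticality. The order is
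\begin{equation}
\frac12+\frac{\beta}{d+2},
\end{equation}
where $\beta$ is found by power counting. It vanishes at $\beta=-(d+2)/2$, the threshold at which the variance of the most singular term blows up (see Hairer~\cite{H25}). For \eqref{eq:intro} the order is $1/6$ as soon as the solution visits a point where $G(G'+fG)\neq0$. The theorem counts measurements and not arithmetic operations. It bounds errors in probability in a weak norm, up to an arbitrarily small loss in the exponent. The noise before the starting time is regarded as known.

The upper bound rests on a Sobolev estimate for the Malliavin derivative of the solution, Proposition~\ref{prop:reg}. For the lower bound we perturb the noise in many small cells, show that the perturbation acts on the solution like a change of a renormalisation constant, and then integrate by parts in the directions that the algorithm has not seen. Several ideas come from earlier work. Besov spaces of modelled distributions were proposed for Cameron--Martin shifts by Hairer \& Labb\'e~\cite{HL} and used in this way by Gassiat \& Labb\'e~\cite{GL}. The extra regularity of Malliavin derivatives of \emph{models} is central to \cite{LOTT,HS}. Hairer \& Sch\"onbauer~\cite{HSch} showed that rapidly oscillating shifts of the noise can move renormalisation constants. The Gaussian rotation in the upper bound is due to Maurey and Pisier~\cite{Pi}.

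Section~\ref{sec:setting} contains the assumptions and the facts on regularity structures that we use. Section~\ref{sec:results} states Proposition~\ref{prop:reg}, Theorem~\ref{thm:main} and Corollary~\ref{cor}, which lists examples. All proofs are in Section~\ref{sec:proofs}.

\section{Setting}\label{sec:setting}

Fix $d,m,m'\in\mathbb N$ and $0<t_0<T$. Put $D=d+2$, $\cL=\partial_t-\Delta$ and $\Lambda=(t_0,T)\times\T^d$. Distances, balls, dilations, orders of derivatives and H\"older spaces are parabolic, so time counts twice. The space $H^s$ has the norm $\|(1-\partial_t^2+\Delta^2)^{s/4}\,\cdot\,\|_{L^2(\R\times\T^d)}$. We consider the $\R^m$-valued equation
\begin{equation}\label{eq:spde}
\cL u=\cN(u,\nabla u,\xi),\qquad \cN(u,p,x)=F(u,p)+G(u)x ,
\end{equation}
on $(0,\infty)\times\T^d$.

\begin{assumption}[Noise $\xi$]\label{ass:noise}
The noise is a centred Gaussian $\R^{m'}$-valued distribution with $\E\ip{\xi,\varphi}^2=\|\varphi\|_{H^{-r}}^2$, where $r\in\R$ satisfies $\alpha:=r+2-D/2<1$.
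\end{assumption}

White noise is the case $r=0$. The number $\alpha$ is the regularity of the solution of the linear equation. For $\nu=(\nu_0,\nu_1,\nu_2)\in\mathbb N_0^3$ let $\partial^\nu\cN$ be the derivative of order $\nu_0$ in $u$, $\nu_1$ in $p$ and $\nu_2$ in $x$, and put
\[
|\nu|=\nu_0+\nu_1+\nu_2,\qquad \deg\nu=\nu_0\alpha+\nu_1(\alpha-1)+\nu_2(\alpha-2).
\]

\begin{assumption}[Nonlinearity $\cN$]\label{ass:nonlin}
The functions $F$ and $G$ are smooth, and $F$ is polynomial in $p$. If $\alpha\le0$, then $F$ is a polynomial and $G$ is constant. The number
\[
\beta:=\min\{\deg\nu:\ |\nu|\ge2,\ \partial^\nu\cN\not\equiv0\}
\]
satisfies $\max(\alpha-2,-D/2)<\beta\le\alpha$. If $F$ depends on $p$, then also $\beta\le\alpha-1$.
\end{assumption}

The lower bounds on $\beta$ express subcriticality and the absence of variance blow-up. The upper bounds say that a nonlinear term is at least as singular as the linear ones. They hold whenever the noise is multiplicative or $F$ is nonlinear in $p$, and also if $\alpha\le0$ and $F=F(u)$ is nonlinear. We put
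\begin{equation}\label{eq:exponents}
\sigma=\beta-\alpha+2\in(0,2],\qquad \kappa=\beta+D/2=\sigma+r>0 .
\end{equation}

\begin{assumption}[Local well-posedness]\label{ass:wp}
Equation \eqref{eq:spde} and its initial value satisfy the hypotheses of the existence theorem in \cite[Section~2]{BCCH}. The initial value is the explicit stationary part prescribed there plus a fixed deterministic function.
\end{assumption}

Assumption~\ref{ass:wp} enters only through the following results of \cite{H14,BHZ,CH,HS,BCCH}. We use the reduced regularity structure of \eqref{eq:spde}, truncated at a large fixed degree. The \emph{nominal degree} of a tree is computed by giving the noise symbol $\Xi$ the degree $\alpha-2$. For small $\delta>0$ we give $\Xi$ a slightly lower degree, such that every degree is within $\delta$ of the nominal one. Let $P$ be the heat kernel, $K$ its non-anticipative truncation, $\cR$ the reconstruction operator, $\cP$ the lift of convolution with $P$, and $\cT f$ the Taylor lift of a function $f$. Let $\xi_\eps=\varrho_\eps*\xi$ be a mollification at scale $\eps$ with a compactly supported kernel.

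\begin{itemize}
\item[(R1)] The BPHZ model $Z_\eps(\xi)$ is a polynomial in $\xi_\eps$ of bounded degree, with values in a separable Banach space whose norm is the model norm over a compact time interval ending at $T+1$. As $\eps\to0$ it converges in every $L^p(\Omega)$ to a model $Z(\xi)$.
\item[(R2)] Each model $Z$ has a maximal existence time $T^*(Z)$, which is lower semicontinuous in $Z$. On compact subsets of $(0,T^*)\times\T^d$ the abstract solution $U$ is a modelled distribution of high order that depends continuously on $Z$. The solution of \eqref{eq:spde} is $u=\cR U$ for $Z=Z(\xi)$.
\item[(R3)] For $Z=Z_\eps(\xi)$ the function $u_\eps=\cR U$ solves $\cL u_\eps=\cN(u_\eps,\nabla u_\eps,\xi_\eps)+C_\eps(u_\eps,\nabla u_\eps)$ with a deterministic counterterm $C_\eps$. Adding $\cT f$ to the abstract right hand side adds the smooth function $f$ to this equation. It does not change $C_\eps$, which involves only derivatives of $\cN$.
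\end{itemize}

Errors are measured in the space $\cX$, the dual of the closure of $C_c^\infty(\Lambda;\R^m)$ in $H^{D+1}$.

A \emph{linear measurement} is a Borel functional $L$ of the noise such that $h\mapsto L(\xi+h)$ is affine on $C^\infty_c$ for every $\xi$. Every Wiener integral has such a version: take its limit along fast smooth approximations where that limit exists, and zero elsewhere. An \emph{algorithm with $N$ measurements} is given the noise on $\{t<t_0\}$, which plays the role of the initial value, and an independent random seed. It makes $N$ linear measurements, each of which may depend measurably on everything seen before. It returns a measurable function $Y_N\in\cX$ of these data. It is \emph{non-adaptive} if the measurements are fixed in advance.

\section{The optimal order of strong approximation for SPDEs}\label{sec:results}

The Malliavin derivative of a functional of $\xi$ lies naturally in $H^{-r}$. Our first result says that for the solution of \eqref{eq:spde} it has almost $\kappa=\sigma+r$ further derivatives.

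\begin{proposition}\label{prop:reg}
Let $\delta>0$ be small and let $Z_0$ be a model with $T^*(Z_0)>T$. Then there are a ball $\cO$ centred at $Z_0$ and a constant $C$ with the following property. For all small $\eps$, all $\xi$ with $Z_\eps(\xi)\in\cO$ and all $\varphi\in C_c^\infty(\Lambda;\R^m)$ there is a smooth function $w_\varphi$, supported in $[0,T+1]\times\T^d$, such that
\begin{equation}\label{eq:reg}
\frac{d}{ds}\ip{u_\eps(\xi+sh),\varphi}\Big|_{s=0}=\ip{w_\varphi,h},\qquad
\|w_\varphi\|_{H^{\sigma-2\delta}}\le C\|\varphi\|_{H^{D/2}}
\end{equation}
for every distribution $h$ that vanishes on $\{t<t_0\}$.
\end{proposition}

The proof is given in Subsection~\ref{sec:proofprop}. For the lower bound we need the most singular part of the nonlinearity,
\begin{equation}\label{eq:flat}
\cN^\flat_u(q,p,x)=\sum_{|\nu|\ge2,\ \deg\nu=\beta}\frac1{\nu!}\,\partial^\nu\cN(u,0,0)\big[q^{\nu_0},p^{\nu_1},x^{\nu_2}\big].
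\end{equation}
Let $n\ge2$ be the largest $|\nu|$ that contributes to \eqref{eq:flat}, and let $\cN^*_u$ be the part with $|\nu|=n$. For $\psi\in C_c^\infty(\R^{1+d};\R^{m'})$ define
\begin{equation}\label{eq:B}
\cB_u(\psi)=\int_{\R^{1+d}}\cN^*_u\big(G(u)\psi,\,G(u)\nabla\psi,\,\cL\psi\big)\,dz\in\R^m .
\end{equation}
Thus $\cB_u\equiv0$ means that the leading term, with frozen coefficients, is a total derivative. If $\alpha\le0$, then $\cB_u$ does not depend on $u$, since one more $u$-derivative would contradict the choice of $\beta$ or of $n$. If $\alpha>0$, then the solution is continuous. In both cases we can define the event
\[
\Omega_*=\big\{T^*>T\text{ and }\cB_{u(z)}\not\equiv0\text{ for some }z\in\Lambda\big\}.
\]

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:noise}--\ref{ass:wp} hold, so that $\kappa/D=\frac12+\frac{\beta}{d+2}$.
\begin{itemize}
\item[(i)] There are non-adaptive algorithms $Y_N$ with $N$ measurements such that for every $\eta>0$
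\[
\lim_{N\to\infty}\P\big(T^*>T,\ \|u-Y_N\|_\cX>N^{-\kappa/D+\eta}\big)=0 .
\]
\item[(ii)] For every sequence of algorithms $Y_N$ with $N$ measurements and every $\eta>0$
\[
\lim_{N\to\infty}\P\big(\Omega_*\cap\{\|u-Y_N\|_\cX\le N^{-\kappa/D-\eta}\}\big)=0 .
\]
\end{itemize}
\end{theorem}

Theorem~\ref{thm:main} is proved in Subsection~\ref{sec:proofthm}. If $\P(\Omega_*)>0$, part (ii) also bounds from below the mean square error in every stronger norm, for instance in $C([t_0,T];L^2)$. If $\cB\equiv0$, as for a nonlinearity in divergence form, we claim only part (i).

The condition $\cB\equiv0$ plays the role of the commutativity conditions in \cite{JR,BJK}. Indeed, let $\alpha>0$, let $G_i$ be the columns of $G$, and let $F(u,p)=\sum_kf(u)(p_k,p_k)$ with $f(u)$ symmetric and bilinear. Then
\begin{equation}\label{eq:comm}
\cB_u(\psi)=\sum_{i,j}G_i'G_j\int\psi_j\,\partial_t\psi_i+\sum_{i,j}\big(G_i'G_j+f(G_i,G_j)\big)\int\nabla\psi_i\cdot\nabla\psi_j .
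\end{equation}
The first sum pairs Lie brackets with L\'evy areas. The second has no counterpart for ordinary equations, and it obstructs higher orders even for commutative noise.

\begin{corollary}[Examples]\label{cor}
The optimal order in the sense of Theorem~\ref{thm:main} is as follows.
\begin{center}
\begin{tabular}{lccccc}
equation & $d$ & $r$ & $\alpha$ & $\beta$ & order\\ \hline
generalised KPZ \eqref{eq:intro}, $G(G'+fG)\not\equiv0$ & $1$ & $0$ & $1/2$ & $-1$ & $1/6$\\
$P(\Phi)_2$, polynomial $F(u)$ of degree $\ge2$ & $2$ & $0$ & $0$ & $0$ & $1/2$\\
$\Phi^4_3$, $F(u)=-u^3$ & $3$ & $0$ & $-1/2$ & $-3/2$ & $1/5$\\
subcritical $\Phi^4_4$, $F(u)=-u^3$ & $4$ & $(0,1]$ & $r-1$ & $3r-3$ & $r/2$\\
non-abelian Yang--Mills--DeTurck & $2$ & $0$ & $0$ & $-1$ & $1/4$\\
non-abelian Yang--Mills--DeTurck & $3$ & $0$ & $-1/2$ & $-2$ & $1/10$
\end{tabular}
\end{center}
In the first row $\Omega_*$ is the event that $T^*>T$ and $G(G'+fG)(u)$ does not vanish identically on $\Lambda$. In the other rows the noise is additive with $G=\mathrm{Id}$, and $\Omega_*=\{T^*>T\}$.
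\end{corollary}

The short proof is in Subsection~\ref{sec:proofcor}.

\section{Proofs}\label{sec:proofs}

In exponents, $\theta$ and $C$ denote positive constants that depend only on the equation, and in particular not on $\delta$. They may change from line to line. Implicit constants in $\lesssim$ may depend on $\delta$, on the ball $\cO$ and on fixed test functions. They do not depend on $\eps$, $N$, the scales $\ell,\mu$ below, or the model in $\cO$.

For $p\in\{2,\infty\}$ let $\cD^\gamma_p$ be the space $\cD^\gamma_{p,\infty}$ of \cite{HL}, over a bounded time interval. Its elements $V$ have components in $L^p$, and the component of degree $\zeta$ of $V(\cdot+h)-\Gamma_{\cdot+h,\cdot}V(\cdot)$ has $L^p$ norm $O(|h|^{\gamma-\zeta})$. We write $\|\cdot\|_\gamma$ for the norm of $\cD^\gamma_\infty$, and $\|\cdot\|_{\gamma;s}$ for its restriction to $\{t\le s\}$. Exponents are always chosen so as to avoid degrees of trees. We use the following facts.
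\begin{itemize}
\item[(R4)] For $\gamma>0$, the operator $\cR$ is bounded from $\cD_p^\gamma$ to $H^{s}_{\mathrm{loc}}$ if $s<0$ lies below all degrees that occur. The operator $\cP$ maps $\cD^\gamma_p$ to $\cD^{\gamma+2}_p$, and $\cR\cP=P*\cR$. Moreover $\cD_2^\gamma$ embeds in $\cD_\infty^{\gamma'}$ for $0<\gamma'<\gamma-D/2$. See \cite[Theorems~3.1, 4.1 and 5.1]{HL}.
\item[(R5)] If $V$ vanishes for $t\le t_0/2$ and $\gamma>0$, then $\|\cP V\|_{\gamma+2;s}\lesssim\|V\|_{\gamma;s}$, because $P$ is non-anticipative. See \cite[Proposition~7.2 and the proof of Theorem~7.1]{H14}.
\end{itemize}
We also use a consequence of the interpolation formula for trigonometric polynomials.
\begin{itemize}
\item[(TP)] A Banach space valued trigonometric polynomial of degree at most $k$ and its derivative are bounded by $C_k$ times the sum of its norms at $2k+1$ equidistant points.
\end{itemize}

\subsection{Proof of Proposition~\ref{prop:reg}}\label{sec:proofprop}

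By (R2) there are $T<T_1<T_2<T+1$ and a ball $\cO$ around $Z_0$ on which $T^*>T_2$ and $U$ is bounded on $[t_0/4,T_2]\times\T^d$. All models in this subsection are of the form $Z_\eps(\xi)\in\cO$. Let $A_0$ and $A_1$ be $\partial_u\cN(U,\nabla U,\Xi)$ and $\partial_p\cN(U,\nabla U,\Xi)$, multiplied by a smooth cut-off in time that equals one on $[t_0/2,T_1]$ and is supported in $(t_0/4,T_2)$. Put $AV=A_0V+A_1\nabla V$.

For smooth $f$ vanishing for $t\le t_0/2$, let $Sf$ be the derivative of $u_\eps$ with respect to an added source $f$. Differentiating (R3) shows that, for $t\le T_1$,
\begin{equation}\label{eq:lin}
Sf=\cR V,\qquad V=\cP AV+\cT(P*f),
\end{equation}
and that the derivative of $u_\eps$ in the direction $h$ of the noise is $S(G(u_\eps)\,\varrho_\eps*h)$. This is the tangent equation, cf.\ \cite{Sch}.

We next count degrees. By induction over trees and $\beta>\alpha-2$, every tree other than $\Xi$ on the right hand side of the equation has nominal degree above $\alpha-2$. Hence
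\begin{equation}\label{eq:U}
U=u^\flat\mathbf 1+G(u^\flat)\,\cI(\Xi)+(\text{trees of nominal degree}>\alpha).
\end{equation}
Here $u^\flat$ is bounded in $C^\theta$. If $\alpha>0$, then $u^\flat=u_\eps$ is bounded in $C^{\alpha-\delta}$. A tree in $A_0$ that comes from $\partial^\nu\cN$ has nominal degree at least $\deg\nu-\alpha$, and one in $A_1$ at least $\deg\nu-\alpha+1$. Assumption~\ref{ass:nonlin}, which also covers the terms with $|\nu|=1$, therefore gives
\begin{equation}\label{eq:degrees}
\text{nominal degrees in $A_0$ are }\ge\sigma-2,\qquad\text{nominal degrees in $A_1$ are }\ge\sigma-1 .
\end{equation}
The product estimate \cite[Theorem~4.7]{H14} holds, with the same proof, when one factor is in $\cD^\gamma_2$. So $A$ maps $\cD^\gamma_p$ to $\cD_p^{\gamma+\sigma-2-\delta}$, and (R4) yields
\begin{equation}\label{eq:gain}
\|\cP AV\|_{\cD_p^{\gamma+\sigma-\delta}}\lesssim\|V\|_{\cD^\gamma_p}\qquad\text{for }\gamma>2-\sigma+\delta,\quad p\in\{2,\infty\}.
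\end{equation}

Fix $2-\sigma<\gamma_1<\gamma_2<2$, independently of $\delta$, such that $[\gamma_1,\gamma_2]$ contains no nominal degree. For small $\delta$ it contains no degree, and $\gamma_2<\gamma_1+\sigma-\delta$. Let $|V|_s$ be the supremum over $\{t\le s\}$ of the components of $V$ of degree below $\gamma_1$. Separating increments below and above a scale $\mu\in(0,1]$ gives
\begin{equation}\label{eq:interp}
\|V\|_{\gamma_1;s}\lesssim\mu^{\gamma_2-\gamma_1}\|V\|_{\gamma_2;s}+\mu^{-C}|V|_s .
\end{equation}

\begin{lemma}\label{lem:apriori}
If $V,W\in\cD_\infty^{\gamma_1}$ vanish for $t\le t_0/2$ and $V=\cP AV+W$ for $t\le T_1$, then $\|V\|_{\gamma_1;T_1}\lesssim\|W\|_{\gamma_1;T_1}$.
\end{lemma}

\begin{proof}
Put $\bar V=V-W$ and $c=\|W\|_{\gamma_1;T_1}$. By (R5) and the product estimate, $\|\bar V\|_{\gamma_2;s}\lesssim\|\bar V\|_{\gamma_1;s}+c$ for $s\le T_1$. By \eqref{eq:interp} with a small fixed $\mu$, it follows that $\|\bar V\|_{\gamma_2;s}\lesssim|\bar V|_s+c$. Comparing $\bar V(t,x)$ with its expansion around $(t-\mu^2,x)$ gives
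\[
|\bar V|_{s}\lesssim|\bar V|_{s-\mu^2}+\mu^{\gamma_2-\gamma_1}\|\bar V\|_{\gamma_2;s}.
\]
For a second small fixed $\mu$ we obtain $|\bar V|_s\lesssim|\bar V|_{s-\mu^2}+c$. Since $|\bar V|_{t_0/2}=0$, finitely many steps prove the claim.
\end{proof}

Now let $f$ be smooth and supported in $[t_0/2,T_2]\times\T^d$. Define $V_0=\cT(P*f)$ and $V_{j+1}=\cP AV_j$. Since $f$ and the model are smooth, these jets are defined to every order, and we estimate their truncations. Plancherel's theorem shows that $\|V_0\|_{\cD_2^{2-\sigma+2\delta}}\lesssim\|f\|_{H^{-\sigma+2\delta}}$. By \eqref{eq:gain}, the same bound holds for $V_j$ in $\cD_2^{2-\sigma+2\delta+j(\sigma-\delta)}$.

Choose $j_0$ such that this exponent exceeds $\gamma_1+D/2$. Then (R4) gives $\|V_{j_0}\|_{\gamma_1}\lesssim\|f\|_{H^{-\sigma+2\delta}}$. The difference $V-\sum_{j<j_0}V_j$ solves the equation of Lemma~\ref{lem:apriori} with $W=V_{j_0}$, so it obeys the same bound. All degrees in $V$ are at least $\min(\alpha-\delta,0)>-D/2$. Reconstructing term by term, we get
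\begin{equation}\label{eq:S}
|\ip{Sf,\varphi}|\lesssim\|f\|_{H^{-\sigma+2\delta}}\|\varphi\|_{H^{D/2}} .
\end{equation}

Finally take $f=\chi_1G(u_\eps)\,\varrho_\eps*h$, where the cut-off $\chi_1(t)$ equals one on $[3t_0/4,T]$ and is supported in $(t_0/2,T_2)$. If $h$ vanishes for $t<t_0$, causality shows that $\ip{Sf,\varphi}$ is the derivative in \eqref{eq:reg}. If $G$ is not constant, then $\alpha>0$ and $\beta\le2\alpha-2$, so $\sigma\le\alpha$. Multiplication by $\chi_1G(u_\eps)\in C^{\alpha-\delta}$ is then bounded on $H^{-\sigma+2\delta}$. In all cases $\|f\|_{H^{-\sigma+2\delta}}\lesssim\|h\|_{H^{-\sigma+2\delta}}$, and \eqref{eq:reg} follows from \eqref{eq:S} by duality. The function $w_\varphi$ is smooth because it is a mollification. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofthm}

Fix $\eta>0$, and let $\delta$ be small in terms of $\eta$ and the equation. Write $c\,\cO$ for the ball concentric with $\cO$ whose radius is multiplied by $c$. The space of models is separable. It therefore suffices to prove each claim on the event $\{Z(\xi)\in\frac12\cO\}$, for a sufficiently small ball $\cO$ around an arbitrary model $Z_0$. In part (i) we may assume that $T^*(Z_0)>T$, and in part (ii) that $Z_0$ has the property that defines $\Omega_*$.

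\subsubsection{The upper bound}

Let $\chi_2\in C_c^\infty((-1,T+4))$ equal one on $[0,T+3]$. Let $E_\ell$ be the space of $\R^{m'}$-valued functions whose components are combinations of
\[
\chi_2(t)\,e^{2\pi i(jt/(T+5)+k\cdot x)},\qquad |j|\le\ell^{-2},\quad |k|\le\ell^{-1}.
\]
Choose $\ell\asymp N^{-1/D}$ with $\dim E_\ell\le N$, and measure $\xi$ against a basis of $E_\ell$. Let $\mathcal G_\ell$ be generated by these measurements and by the noise on $\{t<t_0\}$. Write $\xi=\xi^0+\xi^1$ with $\xi^0=\E[\xi\,|\,\mathcal G_\ell]$, and let $\tilde\xi^1$ be an independent copy of $\xi^1$. The output $Y_N$ is the solution driven by $\xi^0+\tilde\xi^1$, or zero if that solution does not exist beyond time $T$.

The Gaussian distribution $\xi^1$ is independent of $\mathcal G_\ell$, vanishes for $t<t_0$ and annihilates $E_\ell$. Let $w$ be smooth and supported in $[0,T+1]\times\T^d$. Truncating its Fourier series and using $\sigma+r=\kappa$ gives
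\begin{equation}\label{eq:approx}
\E\ip{w,\xi^1}^2\le\inf_{w'\in E_\ell}\|w-w'\|^2_{H^{-r}}\lesssim\ell^{2\kappa-4\delta}\|w\|^2_{H^{\sigma-2\delta}} .
\end{equation}

Put $\xi^{(s)}=\xi^0+\xi^1\cos s+\tilde\xi^1\sin s$. For each $s$, the noise $\xi^{(s)}$ has the same conditional law given $\mathcal G_\ell$ as $\xi$. Its derivative $\dot\xi^{(s)}$ is independent of $\xi^{(s)}$ and has the law of $\xi^1$. The first property gives
\[
\E\|Z(\xi^{(s)})-Z(\xi)\|\le2\,\E\big\|Z(\xi)-\E[Z(\xi)\,|\,\mathcal G_\ell]\big\| .
\]
The right hand side tends to zero as $\ell\to0$ by martingale convergence, since $Z(\xi)$ depends only on the noise before time $T+3$. By (R1), the map $s\mapsto Z_\eps(\xi^{(s)})$ is a trigonometric polynomial of bounded degree. Hence (TP) yields
\begin{equation}\label{eq:stay}
\lim_{\ell\to0}\ \limsup_{\eps\to0}\ \E\sup_s\|Z_\eps(\xi^{(s)})-Z(\xi)\|=0 .
\end{equation}

Let $(\varphi_j)\subset C_c^\infty(\Lambda;\R^m)$ be an orthonormal basis of the predual of $\cX$. The embedding of this space into $H^{D/2}$ is Hilbert--Schmidt. We condition on $\xi^{(s)}$ and apply Proposition~\ref{prop:reg} and \eqref{eq:approx} to obtain
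\begin{equation}\label{eq:speed}
\E\Big[1_{Z_\eps(\xi^{(s)})\in\cO}\,\big\|\partial_su_\eps(\xi^{(s)})\big\|_\cX^2\Big]
\lesssim\ell^{2\kappa-4\delta}\sum_j\|\varphi_j\|^2_{H^{D/2}}\lesssim\ell^{2\kappa-4\delta}.
\end{equation}
By \eqref{eq:stay}, on $\{Z(\xi)\in\frac12\cO\}$ the whole path $Z_\eps(\xi^{(s)})$ stays in $\frac23\cO$, outside an event of small probability. We integrate over $s\in[0,\pi/2]$, use \eqref{eq:speed} and let $\eps\to0$. This gives, for $b>0$,
\[
\P\big(Z(\xi)\in\tfrac12\cO,\ \|u-Y_N\|_\cX>b\big)\lesssim o(1)+b^{-2}\ell^{2\kappa-4\delta}.
\]
Taking $b=N^{-\kappa/D+\eta}$ proves (i).

\subsubsection{The lower bound}

We begin with an inequality in finite dimensions.

\begin{lemma}\label{lem:gauss}
Let $\zeta$ be a standard Gaussian vector in $\R^M$. Let $y_i=\chi_ig(\zeta_i)$, where $|\chi_i|\le1$, $g\in C_c^\infty(\R)$ and $\E g(\zeta_1)=0$. Let $\Psi$ be a function of $N\le M$ adaptively chosen linear functionals of $\zeta$. Let $\Phi$ be $C^1$ with $|\nabla\Phi|\le L$ on an open set that contains the support of a locally Lipschitz function $\vartheta\colon\R^M\to[0,1]$. Then for all $b>0$
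\[
\E\big[\vartheta\,1_{|\Phi-\Psi|<b}\;y\cdot\nabla\Phi\big]\le C_g\Big(b\sqrt M\,\big(1+(\E|\nabla\vartheta|^2)^{1/2}\big)+L\sqrt N\Big).
\]
\end{lemma}

\begin{proof}
By Gram--Schmidt we may assume that the measured directions are orthonormal. Let $Q$ be the projection onto their span and $Q^\perp=I-Q$. By induction on $N$, the measured values are independent standard Gaussians, and given them $Q^\perp\zeta$ is standard Gaussian on the range of $Q^\perp$.

Let $\zeta''$ be an independent copy of $\zeta$ and put $\zeta'=Q^\perp\zeta+Q\zeta''$. Then $\zeta'$ is standard Gaussian and independent of $Q$, and $\E|\zeta-\zeta'|^2=2N$. The map $\zeta\mapsto y$ is Lipschitz, and the coordinates of $y(\zeta')$ are independent, centred and bounded. Hence $\E|Qy|^2\le C_gN$. Replacing $y$ by $Q^\perp y$ in the claim therefore costs at most $C_gL\sqrt N$.

Let $\pi(x)=\max(-b,\min(x,b))$. Given the measurements, $\Psi$ and $Q$ are constant, and Gaussian integration by parts on the range of $Q^\perp$ gives
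\[
\E\big[\vartheta\,1_{|\Phi-\Psi|<b}\,Q^\perp y\cdot\nabla\Phi\big]
=\E\big[\pi(\Phi-\Psi)\,\big(\vartheta I-Q^\perp y\cdot\nabla\vartheta\big)\big],
\]
where now $I=y\cdot Q^\perp\zeta-\operatorname{tr}(Q^\perp\nabla y)$ is the Gaussian divergence. It satisfies $\E I^2\le\E(|y|^2+\|\nabla y\|_{HS}^2)\le C_gM$. Since $|\pi|\le b$ and $|y|^2\le C_gM$, the claim follows.
\end{proof}

The next lemma selects the test functions. The integer $J$ will be chosen large in terms of $\delta$.

\begin{lemma}\label{lem:test}
After shrinking $\cO$, there exist $\psi=\Delta^J\psi_0$ with $\psi_0$ smooth and supported in the unit ball, $\chi\in C_c^\infty(\Lambda;[0,1])$, $\varphi\in C_c^\infty(\Lambda;\R^m)$ and $c>0$ such that
\[
\ip{S(\chi\,\cB_{u_\eps}(\psi)),\varphi}\ge c\qquad\text{whenever }Z_\eps(\xi)\in\cO .
\]
\end{lemma}

\begin{proof}
Choose $z_0\in\Lambda$ at which $\cB_{u(z_0)}\not\equiv0$ for the model $Z_0$. In Fourier variables, the symmetric $n$-linear form of $\cB_{u(z_0)}$ has a polynomial symbol on the hyperplane where the $n$ frequencies sum to zero. Replacing $\psi_0$ by $\Delta^J\psi_0$ multiplies this symbol by $\pm\prod_i|k_i|^{2J}$, where $k_i$ are the spatial frequencies. This factor is nonzero almost everywhere on the hyperplane. So $\cB_{u(z_0)}(\Delta^J\psi_0)\ne0$ for some $\psi_0$, and by homogeneity we can rescale $\psi_0$ into the unit ball. By (R2), after shrinking $\cO$ there is $e\in\R^m$ with $e\cdot\cB_{u_\eps}(\psi)\ge1$ on a fixed neighbourhood of $z_0$.

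Let $\chi$ be a bump function of radius $\mu$ at $z_0$. Let $\chi'$ be a bump function of radius $2\mu$ that equals one on the support of $\chi$. Put $\varphi=e\,\cL^*\chi'$, $f=\chi\cB_{u_\eps}(\psi)$ and $V_0=\cT(P*f)$. Then
\[
\ip{P*f,\varphi}=\int e\cdot f\gtrsim\mu^D,\qquad \|V_0\|_{\gamma_1}\lesssim\mu^{2-\gamma_1}.
\]
By Lemma~\ref{lem:apriori} and (R5), the solution of \eqref{eq:lin} satisfies $\|V-V_0\|_{\gamma_2;T_1}\lesssim\mu^{2-\gamma_1}$. By causality, $V-V_0$ vanishes at the point $z_0-(\mu^2,0)$. The function $\varphi$ is $\mu^{D-2}$ times a normalised test function at scale $\mu$. The reconstruction bound at that point thus gives $|\ip{\cR(V-V_0),\varphi}|\lesssim\mu^{D+\gamma_2-\gamma_1}$. It remains to fix $\mu$ small.
\end{proof}

\paragraph{Gaussian coordinates at scale $\ell$.}
For small $\ell$ put $\lambda=1/\lfloor\ell^{\delta-1}\rfloor$. Let $z$ range over the $M\asymp\lambda^{-D}$ points of the lattice $\lambda^2\mathbb Z\times\lambda\mathbb Z^d$ that lie in the support of $\chi$. Define
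\[
\psi_z=c_\ell\,\ell^\alpha\,\psi\big((\cdot-z)/\ell\big),\qquad h_z=\cL\psi_z ,
\]
where $c_\ell>0$ is such that $\|h_z\|_{H^r}=1$. Scaling, $\alpha-2=r-D/2$ and the vanishing moments of $\psi$ show that $c_\ell\asymp1$. The $h_z$ have disjoint supports in $\Lambda$, and $\psi$ is a Laplacian. Therefore
\begin{equation}\label{eq:bessel}
\Big\|\sum_za_zh_z\Big\|_{H^{-s}}\lesssim\ell^{r+s}\,|a|,\qquad a\in\R^M,
\end{equation}
for $s=0$ and $s=2$, and by interpolation for $s\in[0,2]$.

The kernel $k$ of $(1-\partial_t^2+\Delta^2)^{r/2}$ satisfies $|\Delta^{2J}k(z)|\lesssim|z|^{-D-2r-4J}$ for $z\neq0$. Hence $|\ip{h_z,h_{z'}}_{H^r}|\lesssim(\ell/\lambda)^{4J+D+2r}$ for $z\ne z'$. For large $J$, the Gram matrix $\Sigma$ of the $h_z$ thus satisfies $\|\Sigma-\mathrm{Id}\|_{HS}\to0$ as $\ell\to0$. Decompose
\[
\xi=\xi^\perp+\sum_z\zeta_zh_z ,
\]
where $\zeta$ is centred Gaussian with covariance $\Sigma^{-1}$ and independent of $\xi^\perp$. \emph{From now on we give $\zeta$ the standard Gaussian law instead.} The density of the new law with respect to the old one tends to $1$ in $L^2$. So probabilities change by $o(1)$, and the moment bounds in (R1) remain valid.

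Choose $g\in C_c^\infty(\R)$ such that $\E[g(\zeta_z)\zeta_z^j]$ equals $0$ for $0\le j\le n-2$ and $1$ for $j=n-1$. Put
\[
y_z=\chi(z)g(\zeta_z),\qquad\Phi=\ip{u_\eps,\varphi},\qquad\iota=n\,c_\ell^n\,(\ell/\lambda)^D\,\chi\,\cB_{u_\eps}(\psi).
\]
The main estimate says that the rapidly oscillating perturbation $\ell^{-\beta}\sum_zy_zh_z$ of the noise acts like the slowly varying source $\iota$.

\begin{lemma}\label{lem:response}
For large $J$ and uniformly in $\eps\le\ell^2$,
\[
\E\Big[1_{Z_\eps\in\cO}\,\big|\ell^{-\beta}\,y\cdot\nabla_\zeta\Phi-\ip{S\iota,\varphi}\big|\Big]\lesssim\ell^{\theta-C\delta}.
\]
\end{lemma}

The proof takes up the next three paragraphs. We write $u=u_\eps$ and $\tilde\psi_z=\varrho_\eps*\psi_z$. The latter is obtained by rescaling $\tilde\psi=\varrho_{\eps/\ell}*\psi$, which equals $\psi+O(\ell)$ in every $C^k$ and has the same vanishing moments as $\psi$. The supports of the $\tilde\psi_z$ are still disjoint.

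\paragraph{Reduction to an estimate for the source.}
Let $Z_\eps\in\cO$ and define
\[
v=\ell^{-\beta}\sum_zy_zG(u(z))\tilde\psi_z,\qquad
f'=\ell^{-\beta}\sum_zy_z\big(G(u)-G(u(z))\big)\cL\tilde\psi_z .
\]
Then $\ell^{-\beta}y\cdot\nabla_\zeta\Phi=\ip{S(\cL v+f'),\varphi}$. We have $|\partial^kv|\lesssim\ell^{2-\sigma-|k|}$, and $|\ip{v,\varphi}|\lesssim\ell$ because $\int\tilde\psi=0$. The function $f'$ vanishes if $G$ is constant. Otherwise $|f'|\lesssim\ell^{2\alpha-2-\beta-\delta}\le\ell^{-\delta}$.

Put $V_0=\cT v$. Let $V$ and $V^\iota$ solve \eqref{eq:lin} with the sources $\cL v+f'$ and $\iota$. Then $V-V_0-V^\iota$ solves the equation of Lemma~\ref{lem:apriori} with
\[
W=\cP AV_0+\cT\big(P*(f'-\iota)\big).
\]
We need three properties of $W$.
\begin{itemize}
\item[(a)] Since $\|V_0\|_{2-\sigma+2\delta}\lesssim\ell^{-2\delta}$, estimate \eqref{eq:gain} and the classical Schauder estimate give $\|W\|_{\gamma_2}\lesssim\ell^{-2\delta}$.
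\item[(b)] The non-polynomial components of $W$ of degree below $\gamma_2$ are $O(\ell^{2-\gamma_2-\delta})$. Indeed, such a component from $A_0V_0$ has the form $\cI(\tau X^k)$ with $\tau$ in $A_0$, and its coefficient is $O(\ell^{2-\sigma-|k|})$. By \eqref{eq:degrees} we have $\sigma-\delta+|k|<\gamma_2$, which gives the bound. For $A_1\nabla V_0$ the extra derivative is compensated by the extra degree in \eqref{eq:degrees}.
\item[(c)] We have $\cR W=P*(\iota_\ell-\iota)$, where $\iota_\ell=\cR(AV_0)+f'$.
\end{itemize}
Let $k_0$ be a fixed integer that exceeds the absolute values of all degrees. Let $\|\cdot\|_*$ be the norm dual to $C^{k_0}$, and put $e=\ell^{2-\gamma_2-\delta}+\|\iota_\ell-\iota\|_*$. We test $\cR W-\Pi_{z'}W(z')$ at scale $\mu$ around any point $z'$, with test functions dual to the monomials of degree at most one. The reconstruction bound and (a)--(c) then control the polynomial components as well:
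\[
|W|_{T_1}\lesssim\ell^{-2\delta}\mu^{\gamma_2-\gamma_1}+\mu^{-C}e .
\]
If $e\le1$, we choose $\mu$ as a small power of $e$, first here and then in \eqref{eq:interp}. This gives $\|W\|_{\gamma_1;T_1}\lesssim\ell^{-2\delta}e^\theta$. For $e>1$ the same bound follows from (a). Lemma~\ref{lem:apriori} now yields
\[
\big|\ell^{-\beta}y\cdot\nabla_\zeta\Phi-\ip{S\iota,\varphi}\big|\lesssim\ell+\ell^{-2\delta}e^\theta .
\]
By Jensen's inequality it remains to prove
\begin{equation}\label{eq:source}
\E\big[1_{Z_\eps\in\cO}\,\|\iota_\ell-\iota\|_*\big]\lesssim\ell^{\theta-C\delta}.
\end{equation}

\paragraph{Local expansion of the source.}
Since $V_0$ is a Taylor lift, $\cR(AV_0)=(\cR A_0)v+(\cR A_1)\nabla v$. Let $\|\omega\|_{C^{k_0}}\le1$. In the contribution of the cell $z$ to $\ip{\cR(AV_0),\omega}$ we make three replacements. We replace $\cR A_i$ by $\Pi_zA_i(z)$, we drop all trees whose nominal degree exceeds the bound in \eqref{eq:degrees}, and we replace $\omega$ by $\omega(z)$. The function $\tilde\psi_z$ is $\ell^{\alpha+D}$ times a normalised test function at scale $\ell$, and $\alpha+\sigma-2=\beta$. By the reconstruction theorem and the model bounds, each replacement therefore costs $O(\ell^{D+\theta-\delta})$ per cell.

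By \eqref{eq:U}, the remaining trees are those of $\partial_q\cN^\flat_{u^\flat(z)}$ and $\partial_p\cN^\flat_{u^\flat(z)}$ evaluated at $(G\cI(\Xi),G\nabla\cI(\Xi),\Xi)$, where $G=G(u^\flat(z))$. There may also be multiples of $\mathbf 1$ coming from $|\nu|=1$, but these integrate to zero against $\tilde\psi_z$ and $\nabla\tilde\psi_z$.

All factors of the remaining trees have negative degree. For $\alpha\le0$ this is clear. For $\alpha>0$, Assumption~\ref{ass:nonlin} forces every $\nu$ in \eqref{eq:flat} to be $(0,j,0)$ or $(1,0,1)$, so the factor $\cI(\Xi)$ does not occur. Hence $\Pi_z$ involves no recentring, and it maps these trees to the Wick products of $X=K*\xi_\eps$, $\nabla X$ and $\xi_\eps$.

The term $f'$ is $O(\ell^{\theta-\delta})$ unless $(1,0,1)$ occurs in \eqref{eq:flat}. In that case \eqref{eq:U} gives, on the cell $z$,
\[
G(u)-G(u(z))=G'(u(z))\big[G(u(z))(X-X(z))\big]+O(\ell^{\alpha+\theta-\delta}).
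\]
The constant $X(z)$ drops out because $\int\cL\tilde\psi_z=0$, and what remains is the contribution of $\partial_x\cN^\flat$. Since $M\lesssim\ell^{-D}$, we obtain
\begin{equation}\label{eq:cells}
\ip{\iota_\ell,\omega}=\ell^D\sum_zy_z\,\omega(z)\cdot\Theta_z+O(\ell^{\theta-\delta}),
\end{equation}
where
\[
\Theta_z=\ell^{-\beta-D}\int{:}\,d\cN^\flat_{u^\flat(z)}(GX,G\nabla X,\xi_\eps)\,{:}\;\big[G\tilde\psi_z,\,G\nabla\tilde\psi_z,\,\cL\tilde\psi_z\big].
\]
Here $d$ is the differential in $(q,p,x)$, and the colons denote Wick products in $X$, $\nabla X$ and $\xi_\eps$.

\paragraph{Averaging over the cells.}
Write $\Theta_z=\sum_iC_i(u^\flat(z))\Theta_{z,i}$. The sum is finite and the functions $C_i$ are smooth. Each $\Theta_{z,i}$ is $\ell^{-\beta-D}$ times the integral of a Wick monomial of order at most $n-1$ against a component of $\tilde\psi_z$, $\nabla\tilde\psi_z$ or $\cL\tilde\psi_z$. By (R1), $\|\Theta_{z,i}\|_{L^p(\Omega)}\lesssim\ell^{-\delta}$ for all $p<\infty$.

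The function $K*\cL\tilde\psi_z-\tilde\psi_z$ is the convolution of $\tilde\psi_z$ with a fixed smooth function. It is thus $O(\ell^{2J})$ in every $C^k$. On the support of $\tilde\psi_z$ we therefore have
\[
\xi_\eps=\xi^\perp_\eps+\zeta_z\cL\tilde\psi_z,\qquad
X=K*\xi^\perp_\eps+\zeta_z\tilde\psi_z+O\Big(\ell^{2J}\sum_{z'}|\zeta_{z'}|\Big).
\]
We drop the last term. By the binomial formula for Wick products and the model bounds for Wick monomials of lower order, this changes $\Theta_{z,i}$ by $O(\ell)$ in every $L^p(\Omega)$, provided that $J$ is large.

After this change, $\Theta_{z,i}$ is a polynomial in $\zeta_z$ of degree at most $n-1$ whose coefficients depend only on $\xi^\perp$. The coefficient of $\zeta_z^{n-1}$ is a bounded deterministic number $m_i$. Scaling and Euler's identity for the homogeneous polynomial $\cN^*$ give
\begin{equation}\label{eq:top}
\sum_iC_i(u)\,m_i=n\,c_\ell^n\,\cB_u(\tilde\psi).
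\end{equation}
By the choice of $g$, the variables $R_{z,i}=g(\zeta_z)\Theta_{z,i}-m_i$ are, given $\xi^\perp$, centred and independent in $z$. Their $L^2(\Omega)$ norms are $O(\ell^{-\delta})$.

Divide $\Lambda$ into $O(\ell^{-D/2})$ boxes $B$ of side $\ell^{1/2}$. Each contains $O(\ell^{-D/2})$ lattice points. On $\{Z_\eps\in\cO\}$ the function $\chi\,\omega\cdot C_i(u^\flat)$ is bounded in $C^\theta$. Hence, uniformly in $\omega$,
\[
\Big|\ell^D\sum_z\big(\chi\,\omega\cdot C_i(u^\flat)\big)(z)\,R_{z,i}\Big|
\lesssim\ell^D\sum_B\Big|\sum_{z\in B}R_{z,i}\Big|+\ell^{D+\theta/2}\sum_z|R_{z,i}| .
\]
The right hand side has expectation $O(\ell^{D/4-\delta}+\ell^{\theta/2-\delta})$. So we may replace $g(\zeta_z)\Theta_{z,i}$ by $m_i$ in \eqref{eq:cells}. By \eqref{eq:top}, the result is a Riemann sum for $\ip{\iota,\omega}$ with error $O(\lambda^\theta)$. This proves \eqref{eq:source} and Lemma~\ref{lem:response}. \qed

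\paragraph{Conclusion.}
Given $N$, define $\ell$ by $N=\ell^{-D+2(D+3)\delta}$. Since $M\asymp\ell^{-D+D\delta}$, we have $N\le M$ for large $N$. By (R1) and (R2) we can choose $\eps\le\ell^2$ so small that the following holds on $\{Z(\xi)\in\frac12\cO\}$, outside an event of probability $o(1)$:
\begin{equation}\label{eq:eps}
Z_\eps\in\tfrac23\cO,\qquad\|u_\eps-u\|_\cX\le N^{-\kappa/D-\eta},
\end{equation}
where $u$ again denotes the limiting solution.

Condition on $\xi^\perp$ and on the seed. This fixes the noise on $\{t<t_0\}$, and the measurements become affine functions of $\zeta$. We apply Lemma~\ref{lem:gauss} with $\Psi=\ip{Y_N,\varphi}$. By Proposition~\ref{prop:reg} and \eqref{eq:bessel} we can take $L\lesssim\ell^{\kappa-2\delta}$ on $\{Z_\eps\in\cO\}$.

For $\vartheta$ we take a Lipschitz function of $\|Z_\eps-Z_0\|$ that equals one on $\frac23\cO$ and vanishes outside $\frac56\cO$. To bound its gradient, let $\zeta'$ be an independent copy of $\zeta$, and let $\E'$ denote expectation over $\zeta'$. For a unit vector $a\in\R^M$ we have $\partial_aZ_\eps=\E'[(a\cdot\zeta')\,\partial_{\zeta'}Z_\eps]$, so $|\nabla\vartheta|^2\lesssim\E'\|\partial_{\zeta'}Z_\eps\|^2$. Now $\partial_{\zeta'}Z_\eps$ is the derivative at $s=0$ of the trigonometric polynomial $Z_\eps(\zeta\cos s+\zeta'\sin s)$. By (TP) and (R1), $\E|\nabla\vartheta|^2\lesssim\E\|Z_\eps\|^2\lesssim1$.

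Lemma~\ref{lem:test} gives $\ip{S\iota,\varphi}\gtrsim\ell^{D\delta}$ on $\{Z_\eps\in\cO\}$. We average Lemma~\ref{lem:gauss} over the conditioning and combine it with Lemma~\ref{lem:response}. Using $M\lesssim\ell^{-D}$ and $\kappa=\beta+D/2$, we obtain
\begin{align*}
\P\big(Z_\eps\in\tfrac23\cO,\ |\Phi-\Psi|<b\big)
&\lesssim\ell^{\theta-C\delta}+\ell^{-\beta-D\delta}\big(b\,\ell^{-D/2}+\ell^{\kappa-2\delta}\sqrt N\big)\\
&=\ell^{\theta-C\delta}+b\,\ell^{-\kappa-D\delta}+\ell^\delta .
\end{align*}
Take $b=3\|\varphi\|_{H^{D+1}}N^{-\kappa/D-\eta}$. If $\delta$ is small in terms of $\eta$, $\theta$ and $C$, all three terms tend to zero. Together with \eqref{eq:eps} this proves (ii). \qed

\subsection{Proof of Corollary~\ref{cor}}\label{sec:proofcor}

Local well-posedness is established in \cite{H14,BCCH} for the first four rows and in \cite{CCHS2,CCHS3} for the last two. The values of $\alpha$ and $\beta$ follow by inspection, and they satisfy Assumption~\ref{ass:nonlin}. It remains to compute $\cB$.

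For \eqref{eq:intro}, formula \eqref{eq:comm} becomes $\cB_u(\psi)=G(G'+fG)(u)\int(\partial_x\psi)^2$. In the three polynomial rows, $\cB(\psi)$ is a nonzero multiple of $\int\psi^n$, where $n$ is the degree of $F$.

The Yang--Mills--DeTurck equation for a connection $(u_1,\dots,u_d)$ with values in a Lie algebra reads
\[
\cL u_i=\sum_j\Big([u_j,2\partial_ju_i-\partial_iu_j]+[u_j,[u_j,u_i]]\Big)+\xi_i .
\]
Its most singular nonlinear term is the quadratic one. Take elements $e_1,e_2$ of the Lie algebra with $[e_1,e_2]\ne0$. Let the first component of $\psi$ be $e_1\phi_1+e_2\phi_2$ with scalar test functions $\phi_1,\phi_2$, and let the other components vanish. The second component of $\cB(\psi)$ is then $-2[e_1,e_2]\int\phi_1\,\partial_2\phi_2$, which is nonzero for $\phi_1=\partial_2\phi_2\neq0$. \qed

\begin{thebibliography}{99}\small
\bibitem{AGK} L.~Anzeletti, M.~Gerencs\'er, H.~Kremp. Overcoming the spatial order barrier for nonlinear SPDEs with additive space-time white noise. arXiv:2608.28727.
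\bibitem{BJK} S.~Becker, A.~Jentzen, P.~E.~Kloeden. An exponential Wagner--Platen type scheme for SPDEs. arXiv:1309.4648.
\bibitem{BCCH} Y.~Bruned, A.~Chandra, I.~Chevyrev, M.~Hairer. Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} 23 (2021), 869--947.
\bibitem{BHZ} Y.~Bruned, M.~Hairer, L.~Zambotti. Algebraic renormalisation of regularity structures. \emph{Invent. Math.} 215 (2019).
\bibitem{CCHS2} A.~Chandra, I.~Chevyrev, M.~Hairer, H.~Shen. Langevin dynamic for the 2D Yang--Mills measure. \emph{Publ. Math. IH\'ES} 136 (2022).
\bibitem{CCHS3} A.~Chandra, I.~Chevyrev, M.~Hairer, H.~Shen. Stochastic quantisation of Yang--Mills--Higgs in 3D. \emph{Invent. Math.} 237 (2024).
\bibitem{CH} A.~Chandra, M.~Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.
\bibitem{CC} J.~M.~C.~Clark, R.~J.~Cameron. The maximum rate of convergence of discrete approximations for stochastic differential equations. In \emph{Stochastic Differential Systems}, Springer, 1980.
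\bibitem{DG} A.~M.~Davie, J.~G.~Gaines. Convergence of numerical schemes for the solution of parabolic stochastic partial differential equations. \emph{Math. Comp.} 70 (2001), 121--134.
\bibitem{Di} A.~S.~Dickinson. Optimal approximation of the second iterated integral of Brownian motion. \emph{Stoch. Anal. Appl.} 25 (2007).
\bibitem{DGK} A.~Djurdjevac, M.~Gerencs\'er, H.~Kremp. Higher order approximation of nonlinear SPDEs with additive space-time white noise. arXiv:2406.03058.
\bibitem{GL} P.~Gassiat, C.~Labb\'e. Existence of densities for the dynamic $\Phi^4_3$ model. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56 (2020).
\bibitem{GHS} M.~Gerencs\'er, Y.-S.~Hsu, R.~Steele. The sharp rate of probabilistically strong convergence to the KPZ equation. arXiv:2609.02755.
\bibitem{GS} M.~Gerencs\'er, H.~Singh. Strong convergence of parabolic rate 1 of discretisations of stochastic Allen--Cahn-type equations. arXiv:2209.09222.
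\bibitem{Gy} I.~Gy\"ongy. Lattice approximations for stochastic quasi-linear parabolic partial differential equations driven by space-time white noise II. \emph{Potential Anal.} 11 (1999).
\bibitem{H14} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014), 269--504.
\bibitem{H25} M.~Hairer. Renormalisation in the presence of variance blowup. arXiv:2401.10868.
\bibitem{HL} M.~Hairer, C.~Labb\'e. The reconstruction theorem in Besov spaces. \emph{J. Funct. Anal.} 273 (2017); arXiv:1609.04543.
\bibitem{HSch} M.~Hairer, P.~Sch\"onbauer. The support of singular stochastic partial differential equations. \emph{Forum Math. Pi} 10 (2022).
\bibitem{HS} M.~Hairer, R.~Steele. The BPHZ theorem for regularity structures via the spectral gap inequality. \emph{Arch. Ration. Mech. Anal.} 248 (2024), article 9.
\bibitem{JK} A.~Jentzen, P.~E.~Kloeden. Overcoming the order barrier in the numerical approximation of stochastic partial differential equations with additive space-time noise. \emph{Proc. R. Soc. A} 465 (2009).
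\bibitem{JR} A.~Jentzen, M.~R\"ockner. A Milstein scheme for SPDEs. \emph{Found. Comput. Math.} 15 (2015).
\bibitem{LOTT} P.~Linares, F.~Otto, M.~Tempelmayr, P.~Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. arXiv:2112.10739.
\bibitem{MWY} T.~Ma, L.~Wang, H.~Yang. Strong convergence rates for full-discrete approximations of the stochastic Allen--Cahn equations on 2D torus. arXiv:2406.03715.
\bibitem{MGR} T.~M\"uller-Gronbach, K.~Ritter. Lower bounds and nonuniform time discretization for approximation of stochastic heat equations. \emph{Found. Comput. Math.} 7 (2007).
\bibitem{Pi} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986.
\bibitem{Sch} P.~Sch\"onbauer. Malliavin calculus and density for singular stochastic partial differential equations. arXiv:1809.03570.
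\end{thebibliography}

\end{document}
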